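\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist{itemsep=2pt,topsep=4pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}[section]

\newcommand{\Pp}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\An}{\operatorname{An}}

\title{Decomposing $k$-Uniform Hypergraphs into Arbitrary\\ Regular Spanning Subgraphs of Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A perfect matching in a $k$-uniform hypergraph is a $1$-regular spanning subgraph. Baranyai (1975) decomposed complete $k$-graphs into perfect matchings, and Cheng, Glock and Lane recently proved a minimum degree version of his theorem. We show that, for every $k\ge3$, the matchings can be replaced by arbitrary prescribed regular spanning $k$-graphs of bounded degree. The host may be any large regular $k$-graph of minimum codegree at least $(1-\gamma)n$. The only further assumption is a robust form of the necessary divisibility conditions, and an example shows that robustness cannot be omitted. In particular, the existence theorem for $F$-designs extends to every vertex-transitive spanning $F$ of bounded degree. The proof combines an exact fractional decomposition by local random maps with an absorber whose states only permute vertices inside the prescribed subgraphs.
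\end{abstract}

\section{Introduction}

A \emph{$k$-graph} $H$ is a family of $k$-element subsets, called edges, of a vertex set $V(H)$. The \emph{degree} $d_H(I)$ of a set $I$ is the number of edges containing it. We write $\delta_i(H)$ and $\Delta_i(H)$ for the least and the greatest degree of an $i$-set, and degrees of $(k-1)$-sets are also called \emph{codegrees}. We call $H$ \emph{regular} if all its vertices have the same degree. It \emph{decomposes into} $F_1,\ldots,F_N$ if its edges can be partitioned into $N$ parts, the $c$-th of which is a copy of $F_c$. When every $F_c$ equals $F$, this is an \emph{$F$-decomposition}. The complete $k$-graph on $n$ vertices is $K_n^{(k)}$.

The degree conditions that force one perfect matching are now well understood. R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS} found the codegree threshold. In balanced $k$-partite $k$-graphs, the vertex-degree threshold is due to Lo and Markstr\"om~\cite{LM} for $k=3$, to Lu, Wang and Yuan~\cite{LWY} for $k=4$, and to Han, Lu, Wang and Yuan~\cite{HLWY} for all larger $k$. The last paper also describes the recent determination of all the non-partite thresholds. This leaves the stronger question of when \emph{all} the edges of a dense hypergraph can be partitioned into spanning structures, whether perfect matchings or more complicated ones.

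\subsection{Decompositions into spanning subgraphs}

Baranyai~\cite{Bar} proved that $K_n^{(k)}$ decomposes into perfect matchings whenever $k\mid n$. Glock, K\"uhn and Osthus~\cite{GKO} conjectured the same for large regular $k$-graphs of minimum codegree $(1/2+o(1))n$. Joos, K\"uhn and Sch\"ulke~\cite{JKS} obtained an approximate decomposition, and Cheng, Glock and Lane~\cite{CGL} proved the conjecture. Well-known conjectures ask for other spanning subgraphs of $K_n^{(k)}$ in place of matchings: tight Hamilton cycles in the conjecture of Bailey and Stevens~\cite{BS} (see also \cite[Conjecture~48]{CGL}), and wreaths in that of Baranyai~\cite{Bar2} and Katona~\cite{Kat}.

For subgraphs of bounded order there is a general theory. Keevash~\cite{Kee1} proved the existence of designs, and Glock, K\"uhn, Lo and Osthus~\cite{GKLO} extended this to $F$-decompositions for every fixed $F$. Keevash~\cite{Kee2} also constructed resolvable designs, that is, decompositions into clique factors. For spanning subgraphs of graphs, Glock, Joos, Kim, K\"uhn and Osthus~\cite{GJKKO} solved the Oberwolfach problem for large $n$. They conjectured that a large $K_n$ decomposes into any regular spanning graphs of bounded degree whose degrees add up to $n-1$. For general spanning hypergraphs of bounded degree, the closest result is that of Ehard and Joos~\cite{EJ}, who pack them so as to cover all but a small proportion of the edges. We consider the exact question.

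\begin{problem}\label{prob}
Let $k\ge3$, and let $F_1,\ldots,F_N$ be regular $k$-graphs of bounded degree on $n$ vertices. When does $K_n^{(k)}$ decompose into $F_1,\ldots,F_N$?
\end{problem}

\subsection{Divisibility obstructions and main result}

If $H$ decomposes into $F_1,\ldots,F_N$, then $H$ is regular and its degree is the sum of their degrees. Moreover, any common divisor of all degrees of $i$-sets in the $F_c$ divides the degree of every $i$-set in $H$.

In contrast to the case of bounded order, these conditions are not sufficient. Let $n\equiv91\pmod{105}$ and take $n/7$ disjoint copies of $K_7^{(3)}$. Choose edges $abu$ and $a'b'v$ in different copies and replace them by $abv$ and $a'b'u$. The resulting $3$-graph $F$ is $15$-regular. Four pairs have degree $1$, four have degree $4$, and all others have degree $0$ or $5$. So $K_n^{(3)}$ and $N=\binom{n-1}2/15$ copies of $F$ satisfy the conditions above. But $5\nmid n-2$, so in a decomposition every pair of $K_n^{(3)}$ would be one of the eight exceptional pairs of some copy. This is impossible because $8N<\binom n2$.

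Thus a degree of $i$-sets can be relied on only if it occurs often compared with the number of $i$-sets in the host. Our main result shows that this correction is enough.

\begin{theorem}\label{thm:main}
For all $k\ge3$ and $\Delta\ge1$ there are $\gamma>0$, $C$ and $n_0$ such that the following holds for $n\ge n_0$. Let $H$ be a regular $k$-graph on $n$ vertices with $\delta_{k-1}(H)\ge(1-\gamma)n$. Let $F_1,\ldots,F_N$ be regular $k$-graphs on $n$ vertices whose degrees lie in $[\Delta]$ and add up to the degree of $H$. For $2\le i\le k-1$, call an integer $a\ge1$ \emph{$i$-frequent} if
\[
 \bigl|\{(c,I):\ c\in[N],\ |I|=i,\ d_{F_c}(I)=a\}\bigr|\ge Cn^i,
\]
and let $g_i$ be the greatest common divisor of the $i$-frequent integers. Suppose that, for each such $i$, the number $g_i$ divides the degree of every $i$-set in $H$ and in every $F_c$. Then $H$ decomposes into $F_1,\ldots,F_N$.
\end{theorem}

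Frequent integers exist, since $\Omega(n^k)$ pairs $(c,I)$ have positive degree. In the example the degree $1$ occurs more than $n^2/8$ times, so for $k=3$ the bound $Cn^2$ has the right order. We do not optimize $C$ or $\gamma$. Nothing is assumed about the global structure of the $F_c$. They may be pairwise different, and they may be expanders.

Write $\gcd_i(F)$ for the greatest common divisor of the degrees of the $i$-sets in $F$.

\begin{corollary}\label{cor:main}
For all $k\ge3$ and $\Delta\ge1$ there is $C'$ such that the following holds for all large $n$. Let $F,F_1,\ldots,F_N$ be regular $k$-graphs on $n$ vertices with degrees in $[\Delta]$.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item Suppose that each positive codegree that occurs in $F$ occurs at least $C'$ times, as it does when $F$ is vertex-transitive. Then $K_n^{(k)}$ has an $F$-decomposition if and only if $\gcd_i(F)$ divides $\binom{n-i}{k-i}$ for every $i\in[k-1]$.
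\item Suppose that every edge of every $F_c$ contains a pair of degree one. Then $K_n^{(k)}$ decomposes into $F_1,\ldots,F_N$ if and only if their degrees add up to $\binom{n-1}{k-1}$.
\end{enumerate}
\end{corollary}

Part (i) applies, for instance, to all fixed powers of tight Hamilton cycles and to Cayley hypergraphs of bounded degree. Part (ii) applies to arbitrary regular linear $k$-graphs of bounded degree, and to arbitrary factors of tight cycles of length at least $2k-1$. The Bailey--Stevens conjecture and the wreath conjecture, for $n$ large in terms of $k$, are special cases.

As in \cite{HLWY}, we find a fractional solution, turn it into an almost perfect one, and finish by absorption. The first new difficulty is that $F_c$ cannot in general be cut into small pieces. Our fractional solution is therefore a random map of the whole of $F_c$, generated by local rules and corrected by a linear perturbation. The second difficulty is the absorber. The refined absorbers of Delcourt and Postle~\cite{DP} reduce the leftover to a selection from a sparse family of cliques. We show how to cover any selection with the right vertex degrees by permuting vertices inside copies of the $F_c$ that are otherwise fixed.

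\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:frac} contains the fractional decomposition theorem. In Section~\ref{sec:cover} we use it to cover all edges outside a sparse reserve. Section~\ref{sec:abs} constructs the absorber, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\medskip
\noindent\textbf{Conventions.}
We fix $k\ge3$ and $\Delta$, and all hosts have vertex set $V=[n]$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $k$ and $\Delta$ unless stated otherwise, and hierarchies may depend on both. A \emph{factor} is a regular $k$-graph on $n$ vertices with degree in $[\Delta]$. Two vertices of a factor are \emph{neighbours} if they share an edge, and distances refer to this relation. A \emph{partial embedding} of a factor is an injective map from some of its vertices to $V$. For a $(k-1)$-set $S$, let $N_G(S)$ be the set of $v$ with $S\cup\{v\}\in G$.

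\section{Fractional decompositions}\label{sec:frac}

Let $F$ be a factor. Consider a random map $\phi:V(F)\to V$ whose values are drawn one at a time in a fixed order. We call it an \emph{$r$-local map to $H$} if the following hold.
\begin{enumerate}[label=(L\arabic*)]
\item It maps edges of $F$ to edges of $H$, and distinct vertices at distance at most $2$ receive distinct values.
\item Each $x$ has a set of earlier vertices, its \emph{parents}, which includes all its earlier neighbours. Given all earlier values, the law of $\phi(x)$ depends only on the values of the parents, and gives each vertex probability at most $4/n$.
\item The set $\An(x)$, consisting of $x$, its parents, their parents and so on, lies within distance $r$ of $x$.
\end{enumerate}

\begin{theorem}\label{thm:frac}
There are $\alpha_0>0$ and $r_0$ such that the following holds for large $n$. If $H$ is regular with $\delta_{k-1}(H)\ge(1-\alpha_0)n$, then every factor $F$ has an $r_0$-local map $\phi$ to $H$ such that, for all $e\in H$ and $v\in V$,
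\[
 \sum_{f\in F}\Pp(\phi(f)=e)=\frac{|F|}{|H|},
 \qquad
 \sum_{x\in V(F)}\Pp(\phi(x)=v)=1.
\]
\end{theorem}

\noindent\textbf{Proof outline.}
A random greedy map uses the edges of $H$ almost evenly. We perturb its law on a set of well-separated edges of $F$. The effect on the edges of $H$ is a linear operator close to the identity, and inverting it removes the error.

\begin{proof}
Write $\alpha=\alpha_0$. Choose a set $\cF$ of $\Omega(n)$ edges of $F$ at pairwise distance at least $3$. Colour the remaining vertices with $O(1)$ colours so that vertices within distance $2$ have different colours. Order these vertices by colour, and put the vertices of $\cF$ last. Draw each value uniformly from those that do not violate (L1) on the vertices seen so far. Only $O(\alpha n)$ values are excluded at each step. Call this law $\Pp_0$. It satisfies (L2) and (L3) with $r=O(1)$, where the parents are the earlier vertices within distance $2$.

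Let $B$ be a set of $O(1)$ vertices that is closed under taking parents. Under $\Pp_0$, each map $B\to V$ obeying (L1) has probability $(1+O(\alpha))n^{-|B|}$. Fix an edge $f\subseteq B$ and a bijection $\pi$ from $f$ to an edge of $H$. Every other edge inside $B$ has a vertex outside $f$, so a $1-O(\alpha)$ proportion of the extensions of $\pi$ to $B$ obey (L1). Hence every function $t$ of $\phi|_B$ satisfies
\begin{equation}\label{eq:compare}
 \mathbb E_0\bigl[t\cdot\mathbf 1_{\phi|_f=\pi}\bigr]
 =n^{-k}\bigl(\mathbb E_{\rm unif}[\,t\mid\phi|_f=\pi\,]+O(\alpha\|t\|_\infty)\bigr),
\end{equation}
where $\mathbb E_{\rm unif}$ refers to independent uniform values.

Let $\mathcal G$ be the space of real functions on the edges of $H$ with sum zero. Regard $h\in\mathcal G$ as a symmetric function on $V^k$ that vanishes off the edges. It has mean zero, so its Hoeffding decomposition is
\[
 h(v_1,\ldots,v_k)=\sum_{\varnothing\ne J\subseteq[k]}h_{|J|}(v_J).
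\]
Here each $h_j$ is symmetric, has mean zero in each variable, and satisfies $\|h_j\|_\infty\le2^j\|h\|_\infty$. For $f'\in\cF$ put
\[
 t_{f'}:=\sum_{\varnothing\ne J\subseteq f'}\frac{h_{|J|}(\phi(J))}{d_F(J)}.
\]
Given the values outside $\cF$, the restrictions $\phi|_{f'}$ are independent, and each is within $O(\alpha)$ of uniform in total variation. So the conditional mean $\bar t_{f'}$ of $t_{f'}$ is $O(\alpha\|h\|_\infty)$. For small $h$, define $\Pp_h$ by multiplying the conditional law of each $\phi|_{f'}$ by $1+t_{f'}-\bar t_{f'}\in[1/2,3/2]$. This changes each one-vertex conditional probability by a factor of at most $3$. It gives an $O(1)$-local map, in which the parents of $x\in f'$ are the earlier vertices within distance $2$ of $f'$.

For $e\in H$ let
\[
 \ell_h(e):=\frac{n^k}{k!\,|\cF|}\sum_{f\in F}\Pp_h(\phi(f)=e).
\]
Each edge of $F$ meets at most one edge of $\cF$, so $\ell_h=\ell_0+Th$ for a linear operator $T$. The sum of $\ell_h$ does not depend on $h$, so $T$ maps $\mathcal G$ to itself.

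We compute $T$ from \eqref{eq:compare}. Under the uniform law, conditioning on $\phi|_f$ kills the terms of $t_{f'}$ with $J\not\subseteq f$. A set $J\subseteq f'$ of size $j$ lies in $d_F(J)$ edges $f$. Averaging over the bijections $f\to e$ turns $h_j(\phi(J))$ into the mean of $h_j$ over the $\binom kj$ subsets of $e$ of size $j$. There are also $\binom kj$ choices of $J$. Therefore
\[
 Th(e)=h(e)+O(\alpha\|h\|_\infty).
\]
For small $\alpha$, the operator $T$ is invertible on $\mathcal G$, and its inverse has norm at most $2$.

By \eqref{eq:compare} with $t=1$, the function $\ell_0$ differs from its mean by $O(\alpha)$. So there is $h\in\mathcal G$ with $\|h\|_\infty=O(\alpha)$ for which $\ell_h$ is constant. This gives the first identity. The second follows by summing over the edges containing $v$, since both $F$ and $H$ are regular.
\end{proof}

\section{Covering the edges outside a reserve}\label{sec:cover}

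A $k$-graph $G$ is \emph{$(p,\rho)$-typical on} $U\subseteq V$ if, for all $j\le2\Delta$ and all distinct $(k-1)$-sets $S_1,\ldots,S_j\subseteq V$,
\[
 |U\cap N_G(S_1)\cap\cdots\cap N_G(S_j)|=(p^j\pm\rho)|U|.
\]
The aim of this section is the following result.

\begin{theorem}\label{thm:cover}
Let $1/n\ll\beta\ll p$. Let $H$ be a $D$-regular $k$-graph with $\delta_{k-1}(H)\ge(1-\alpha_0)n$. Let $X$ be edge-disjoint from $H$ and $(p,\beta)$-typical on $V$. Suppose that the degrees of the factors $F_c$, $c\in\cC$, add up to $D+r$, where $\beta n^{k-1}\le r\le2\Delta\beta n^{k-1}$. Then $H\cup X$ contains edge-disjoint copies of all these factors which together cover $H$.
\end{theorem}

\subsection{Almost perfect packings}

\begin{theorem}[Ehard, Glock and Joos {\cite[Theorem 1.2]{EGJ}}]\label{thm:egj}
Let $1/D\ll\delta,1/b$ and $\varepsilon=\delta/(50b^2)$. Let $\mathcal H$ be a $b$-graph with $\Delta_1(\mathcal H)\le D$, $\Delta_2(\mathcal H)\le D^{1-\delta}$ and at most $\exp(D^{\varepsilon^2})$ edges. Consider at most $\exp(D^{\varepsilon^2})$ nonnegative functions $\omega$ on its edges, each with $\omega(\mathcal H)\ge D^{1+\delta}\max\omega$. Then some matching $\mathcal M$ satisfies $\omega(\mathcal M)=(1\pm D^{-\varepsilon})\omega(\mathcal H)/D$ for all of them.
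\end{theorem}

We use a weighted form. Suppose that $\mathcal H$ has at most $n^a$ edges, all of bounded size, where $a$ is fixed. Suppose that they carry weights $w\ge0$ adding up to at most $1+o(1)$ at each vertex and at most $n^{-1/3}$ at each pair. Then, for any polynomially many nonnegative functions $\omega$, there is a matching with
\begin{equation}\label{eq:nibble}
 \omega(\mathcal M)=(1+o(1))\sum_{e\in\mathcal H}w(e)\omega(e)\pm\sqrt n\max\omega.
\end{equation}
To see this, scale $w$ by $1-o(1)$ so that the vertex sums are at most $1$. Add $\lceil n^{2/5}\rceil$ isolated edges of weight $1$ on which each $\omega$ takes its maximum. Put $D=n^{a+1}$ and replace each edge $e$ by $\lfloor Dw(e)\rfloor$ copies, made distinct and of equal size by private vertices. Now apply Theorem~\ref{thm:egj} with $D^\delta=n^{1/3}$.

As in \cite{EJ}, we embed all factors simultaneously in a bounded number of rounds, using one matching for each round.

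\begin{lemma}[Almost perfect packing]\label{lem:almost}
Let $H$ be $D$-regular with $\delta_{k-1}(H)\ge(1-\alpha_0)n$, and let the degrees of the factors $F_c$ have sum in $[D-\Delta,D]$. Then there are partial embeddings $\phi_c$ with the following properties.
\begin{enumerate}[label=(P\arabic*),font=\normalfont]
\item The fully embedded edges are mapped to distinct edges of $H$, and the unused edges of $H$ have maximum codegree $o(n)$.
\item Each $\phi_c$ embeds all but $o(n)$ vertices, and each $v\in V$ lies in the image of all but $o(n^{k-1})$ of the $\phi_c$.
\item For $I\subseteq V$ with $1\le|I|\le k-1$, there are $o(n^{k-|I|})$ pairs $(c,f)$ such that $f\in F_c$ is not fully embedded and the image of its embedded part contains $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the local maps given by Theorem~\ref{thm:frac}. Divide each $V(F_c)$ into \emph{rounds} $1,\ldots,R$, with $R=O(1)$, so that parents lie in earlier rounds than their children and no set $\An(x)$ has two vertices in one round. For this, sort the vertices first by $|\An(x)|$ and then by a colouring that separates vertices within distance $2r_0$.

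The \emph{resources} are the edges of $H$ and the pairs $(c,v)$ with $v\in V$. The \emph{step} that gives $x\in V(F_c)$ the value $v$ \emph{uses} the pair $(c,v)$ and the images of the edges whose last vertex is $x$. These resources are distinct by (L1). Let $\lambda_j(s)$ be the expected number of uses of the resource $s$ in round $j$. By Theorem~\ref{thm:frac}, $\sum_j\lambda_j(s)\le1$.

A \emph{configuration} consists of an index $c$, a vertex $x$ of $F_c$, and a possible outcome of the local map on $\An(x)$. Its \emph{mass} is the probability of this outcome, and its \emph{last step} is the step at $x$. There are $O(n^{k-1})$ factors, and by (L2) prescribing $j$ values has probability at most $(4/n)^j$. This gives two estimates.
\begin{itemize}
\item The configurations using a given resource have total mass $O(1)$.
\item Those that also use a second given resource, or are not injective, have total mass $O(1/n)$.
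\end{itemize}
For example, two edges prescribe at least $k+1$ values, and there are $O(n^k)$ choices of $(c,x)$.

A \emph{count} is a bounded nonnegative function $\psi$ on configurations. Its \emph{mean} is the sum of its values weighted by mass. We follow four kinds of \emph{large} counts, which record
\begin{itemize}
\item for each $c$, the number of embedded vertices of $F_c$;
\item for each $v$, the number of pairs $(c,x)$ with $\phi_c(x)=v$;
\item for each $(k-1)$-set $S$, the number of fully embedded edges whose image contains $S$;
\item for each $I$ as in (P3), the number of triples $(c,f,Y)$ with $Y\subseteq f\in F_c$ and $\phi_c(Y)=I$.
\end{itemize}
Each edge or set $Y$ is counted at its last vertex. The means are, respectively, $n$, the number of factors, $(1+o(1))d_H(S)$ and $(1+o(1))d_H(I)$. In each case, non-injective configurations contribute an $O(1/n)$ proportion. We also follow \emph{small} counts, which indicate that the last step uses a given resource, or uses two given edges.

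\smallskip
\noindent\textbf{Separating the rounds.}
Let $\eta=1/\log n$. Independently assign each resource $s$ to at most one round, choosing round $j$ with probability $p_j(s)=(1-\eta)\lambda_j(s)+\eta/R$. Consider a step in round $j$, with the values of the parents given. If all its resources are assigned to round $j$, its \emph{weight} is its conditional probability divided by the product of their numbers $p_j(s)$. Otherwise its weight is zero. Every weight is at most $(\log n)^{O(1)}/n$. Different values of $x$ use different resources. So by Hoeffding's inequality, with high probability the weights of the steps at $x$ add up to $1+o(1)$, for all $c$, $x$ and all possible values of the parents.

The weight of a configuration is the product of the weights of its steps. It is at most $(\log n)^{O(1)}$ times the mass, and for an injective configuration its expectation equals the mass. Let $\Phi_0(\psi)$ be the sum of $\psi$ with respect to these weights.

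We apply McDiarmid's inequality. For a large count of mean $\mu$, reassigning one resource changes $\Phi_0$ by at most $(\log n)^{O(1)}$, and the effects of all resources add up to at most $\mu(\log n)^{O(1)}$. Since $\mu\ge n/2$, we get $\Phi_0=(1+o(1))\mu$. For the small count of a resource $s$, condition on $s$ being assigned to round $j$. Each other resource has effect at most $(\log n)^{O(1)}/n$, and the effects add up to at most $(\log n)^{O(1)}$. So $\Phi_0\le\lambda_j(s)/p_j(s)+o(1)\le1+o(1)$. For the small count of two edges, $\Phi_0\le(\log n)^{O(1)}/n$ always. The failure probabilities are superpolynomially small, so we may fix an assignment for which all these estimates hold.

\smallskip
\noindent\textbf{Running the rounds.}
We embed the rounds in order. We use only steps of positive weight, and embed a vertex only if all its parents are embedded. After round $j$, consider the configurations whose vertices in rounds $1,\ldots,j$ have been embedded with the specified values. Let $\Phi_j(\psi)$ be the sum over these configurations of $\psi$ times the product of the weights of the remaining steps. We maintain that
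\begin{itemize}
\item $\Phi_j=(1+o(1))\mu$ for each large count;
\item for resources assigned to rounds after $j$, the small counts satisfy $\Phi_j\le1+o(1)$ for one resource and $\Phi_j\le n^{-1/2+o(1)}$ for two edges.
\end{itemize}

In round $j$, form an auxiliary hypergraph with one edge for each available step. This edge consists of the position $(c,x)$ and the resources used, and it carries the weight of the step. The weighted degree of a resource, or of two edges of $H$, is the value of $\Phi_{j-1}$ at the corresponding small count. Positions have weighted degree at most $1+o(1)$. Every other pair lies in $O(1)$ auxiliary edges, because the current maps are injective. So \eqref{eq:nibble} applies, and we perform the steps of a matching $\mathcal M$ supplied by it.

Each configuration has at most one vertex in round $j$. Thus for each count there are a constant $\Phi'\ge0$ and a function $\omega\ge0$, neither depending on $\mathcal M$, such that
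\[
 \Phi_{j-1}=\Phi'+\sum_e w(e)\omega(e),\qquad \Phi_j=\Phi'+\omega(\mathcal M).
\]
These are the functions that we use in \eqref{eq:nibble}. A vertex lies in $O(1)$ sets $\An(x)$, so $\max\omega=O(1)$. For a small count belonging to a later round, the last step is still to come and must take one of at most $k$ values, so $\max\omega\le(\log n)^{O(1)}/n$. Hence \eqref{eq:nibble} preserves both estimates.

No resource is used twice, and $\Phi_R$ is the actual value of a count. The first three large counts give (P1) and (P2). By (P1), the fully embedded edges account for all but $o(n^{k-|I|})$ of the fourth count. This gives (P3).
\end{proof}

\subsection{Completing partial embeddings}

Let $\phi$ be a partial embedding of a factor $F$. Let $B$ be the set of unembedded vertices, let $U\subseteq V$ be the set of unused vertices, and put $m=|B|=|U|$. Let $J$ be a graph on $V$ of maximum degree at most $\log n$. We call $(F,\phi,J)$ a \emph{$\xi$-task} if $m\ge n/\log n$ and at least $\xi m$ vertices of $B$ have all their neighbours in $B$. If $J$ is not mentioned, it is empty.

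An edge $f\in F$ is \emph{open} if it meets $B$. A $k$-set $e$ is \emph{possible} for an open edge $f$ if $\phi|_{f\setminus B}$ extends to a bijection $f\to e$ that maps $f\cap B$ into $U$ and maps no pair meeting $B$ to an edge of $J$. For a collection of tasks, the \emph{load} of $e$ is the sum of $m^{-|f\cap B|}$ over all tasks and all open edges $f$ for which $e$ is possible.

The next proof follows the pattern of the blow-up lemma~\cite{KSS}.

\begin{lemma}[Completion]\label{lem:complete}
Let $1/n\ll\beta\ll\rho\ll p,\xi\le1$. Consider at most $n^k$ $\xi$-tasks such that every $k$-set has load at most $\beta$, and let $G$ be $(p,\rho)$-typical on each of their sets $U$. Then the partial embeddings extend to bijections that map all open edges to distinct edges of $G$. These edges can be chosen to have maximum codegree at most $\rho n$.
\end{lemma}

\begin{proof}
Choose $\rho\ll1/t\ll\zeta\ll\sigma\ll p,\xi$. We first complete one task at random, assuming only that $G$ is $(p,2\rho)$-typical on $U$. Write $N(\cS)$ for the common neighbourhood of a family $\cS$ of $(k-1)$-sets. We claim the following.
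\begin{quote}
$(*)$ Let $Z\subseteq U$ with $|Z|\ge\zeta m$. Among any $t$ disjoint families $\cS_1,\ldots,\cS_t$, each of at most $\Delta$ sets, one satisfies $|Z\cap N(\cS_j)|\ge p^\Delta|Z|/2$.
\end{quote}
Indeed, typicality gives
\[
 \sum_{v\in U}\Bigl(\sum_{j=1}^t\bigl(\mathbf 1_{v\in N(\cS_j)}-p^{|\cS_j|}\bigr)\Bigr)^2\le(t+6\rho t^2)m.
\]
If $(*)$ failed, the Cauchy--Schwarz inequality on $Z$ would make the left side at least $\zeta m(tp^\Delta/2)^2$, a contradiction.

Choose a set $B_0\subseteq B$ of $\lfloor\sigma m\rfloor$ vertices at pairwise distance at least $3$, all of whose neighbours lie in $B$. By a random choice, fix $W\subseteq U$ of the same size on which $G$ is $(p,3\rho)$-typical. A \emph{candidate} for $y\in B$ is an unused vertex that is not $J$-adjacent to the image of a neighbour of $y$, and that completes in $G$ every edge at $y$ whose other vertices are embedded.

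Embed $B\setminus B_0$ one vertex at a time, beginning with the neighbourhoods of the vertices of $B_0$, one after another. If $y$ has at least $\zeta^2m$ candidates outside $W$, choose one of these uniformly. Otherwise call $y$ \emph{late}, and choose uniformly among its candidates in $W$. While fewer than $\zeta m$ vertices are late, there are at least $p^\Delta\sigma m/2$ such candidates.

The number of late vertices never reaches $\zeta m$. If it did, the set $Z$ of unused vertices in $U\setminus W$ would have size at least $\zeta m$ at that moment, because $|U\setminus W|=|B\setminus B_0|$. Then $t$ late vertices at pairwise distance at least $3$ would contradict $(*)$.

Fix $v\in U$ and $x\in B_0$. For $v$ to complete all edges at $x$, it suffices that each neighbour of $x$, at its turn, avoids $v$ and lies in at most $\Delta$ further neighbourhoods. At that stage only $O(\sigma m)$ vertices of $U$ are used or in $W$. So this happens with conditional probability at least $\pi:=(p^{2\Delta}/2)^{k\Delta}$. By Chernoff's bound, with probability at least $1/2$ every $v\in U$ completes all edges at $x$ for at least $\pi\sigma m/2$ vertices $x\in B_0$. We condition on this event.

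Now join each $x\in B_0$ to its candidates. This is a balanced bipartite graph of minimum degree at least $\pi\sigma m/3$. By $(*)$, any sets $B'$ and $Z$ of size at least $\zeta m$ on opposite sides span at least $p^\Delta|B'||Z|/3$ edges. After deleting up to $\zeta^2m$ perfect matchings, the minimum degree is still at least $\zeta m$ and any two such sets still span an edge, so Hall's condition holds. Hence there are at least $\zeta^2m$ disjoint perfect matchings. Use a uniformly chosen one to embed $B_0$. Under this random completion, an open edge $f$ is mapped only to possible sets, and to each with probability at most $2k!\,\zeta^{-2k}m^{-|f\cap B|}$.

Complete the tasks in turn in this way, deleting used edges from $G$. Stop if, for some $(k-1)$-set $S$ and some set $U$ that belongs to a task or equals $V$, more than $\rho|U|/(2\Delta)$ edges $S\cup\{v\}$ with $v\in U$ have been used. Until then the remaining $k$-graph is $(p,2\rho)$-typical on the set $U$ of every task. One task adds at most $\Delta$ to each of these counts, and the conditional expectations add up to at most $2k!\,\zeta^{-2k}\beta|U|$. By Freedman's inequality and a union bound, with high probability we never stop.
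\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}

\begin{proof}
Choose $1/n\ll\theta\ll\beta\ll\rho\ll p$. Choose \emph{main} factors whose degrees have sum in $[D-\Delta,D]$. The others are \emph{spare}, and there are between $r/\Delta$ and $r+\Delta$ of them. Apply Lemma~\ref{lem:almost} to the main factors. Let $J_c$ join two vertices if their preimages under $\phi_c$ are within distance $3$.

In each main factor choose $\Omega(n)$ \emph{hubs} at pairwise distance at least $3$. Partition its vertices into the closed neighbourhoods of the hubs and singletons. Select each part independently with probability $\theta$, and erase $\phi_c$ on the selected parts. Let $U_c$ be the set of images freed in this way. The $o(n)$ vertices of $V$ that were not in the image of $\phi_c$ are then made the images of distinct hubs in selected parts.

By Chernoff's bound, with high probability $|U_c|=(1+o(1))\theta n$ and $X$ is $(p,\rho)$-typical on $U_c$, for all $c$. Together with $J_c$ we then have a $\xi$-task, where $\xi=\Omega(1)$. Also with high probability, the $k$-graph $R$ of edges of $H$ that are now uncovered has maximum codegree $O(\theta n)$.

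We bound the load of a $k$-set $e$. Let $f$ be an open edge for which $e$ is possible, and let $I\subsetneq e$ be the image of its embedded part. There are four cases.
\begin{itemize}
\item The set $I$ is empty. Then the vertices of $e$ come from $k$ different selected parts, which has probability at most $\theta^k$. The expected contribution is $O(n^{k-1}\theta^k(\theta n)^{1-k})=O(\theta)$.
\item The edge $f$ contains a newly embedded hub. Then $|I|=1$, and the contribution is $o(1)$ by (P2).
\item Neither of these holds, and Lemma~\ref{lem:almost} did not fully embed $f$. The contribution is $o(1)$ by (P3).
\item Otherwise $f$ was fully embedded, so for given $I$ there are at most $n^{k-|I|}$ pairs $(c,f)$. Some part meeting $f$ must be selected. By the choice of $J_c$, the vertices of $e\setminus I$ come from $k-|I|$ further distinct parts, all selected. This has probability at most $k\theta^{k-|I|+1}$, so the expected contribution is $O(\theta)$.
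\end{itemize}
Different factors are independent, and each contributes $O(1/(\theta n))$. So with high probability all loads are $O(\theta)$. Fix such an outcome.

Greedily split $R$ into $O(\sqrt\theta\,n^{k-1})$ matchings, each with at most $\sqrt\theta\,n$ edges. Give each matching to its own spare factor, and map edges of that factor at pairwise distance at least $3$ onto it. The remaining spare factors start from the empty map. These are $\frac12$-tasks, and $X$ is $(p,\rho)$-typical on their unused sets. Open edges with no embedded vertex add $O(\beta)$ to any load. The other open edges add $O(\theta)$, because each set $I$ with $|I|<k$ lies in $O(\theta n^{k-|I|})$ edges of $R$. Every edge of $H$ is now covered exactly once, and Lemma~\ref{lem:complete} completes all the tasks in $X$.
\end{proof}

\section{Absorbers}\label{sec:abs}

The goal of this section is the following theorem.

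\begin{theorem}\label{thm:abs}
Let $1/n\ll p\ll\alpha$. Let $H,F_1,\ldots,F_N$ satisfy the hypotheses of Theorem~\ref{thm:main} with $\gamma\le p$ and $C=1/p$. Let $Y_0\subseteq X\subseteq H$ with $\Delta_{k-1}(X)\le2pn$. Then there are $\cC\subseteq[N]$ and $A\subseteq H\setminus X$ with $\Delta_{k-1}(A)\le\alpha n$ such that $A\cup Y$ decomposes into $(F_c)_{c\in\cC}$ for every $Y\subseteq X$ satisfying
\begin{equation}\label{eq:admissible}
 d_Y(v)=d_{Y_0}(v)\quad(v\in V),\qquad
 d_Y(I)\equiv d_{Y_0}(I)\pmod{g_{|I|}}\quad(2\le|I|\le k-1).
\end{equation}
\end{theorem}

We need three known results. For $b$-graphs $G$ and $Q$, we call $G$ \emph{$Q$-divisible} if $\gcd_i(Q)$ divides the degree of every $i$-set in $G$, for $0\le i<b$.

\begin{theorem}[Glock, K\"uhn, Lo and Osthus \cite{GKLO}]\label{thm:gklo}
For every $b$-graph $Q$ there is $\varepsilon>0$ such that, for large $m$, every $Q$-divisible $b$-graph on $m$ vertices with minimum codegree at least $(1-\varepsilon)m$ has a $Q$-decomposition.
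\end{theorem}

If $m\equiv b-1\pmod{b!\,M}$, then $M$ divides $\binom{m-i}{b-i}$ for all $0\le i<b$. So for any finite list of $b$-graphs there are arbitrarily large complete $b$-graphs with a $Q$-decomposition for each $Q$ on the list.

A \emph{type} is a $(k-1)$-graph with between $1$ and $\Delta$ edges and no isolated vertex, taken up to isomorphism. The type of a vertex of a factor is that of its link. Fix $q>k+1$ such that $K_{q-1}^{(k-1)}$ has an $L$-decomposition for every type $L$. From now on a \emph{clique} is a copy of $K_q^{(k)}$. Fix a common multiple $M$ of $\Delta!$ and the numbers $\binom{q-i}{k-i}$, $0\le i<k$.

\begin{theorem}[Delcourt and Postle \cite{DP}]\label{thm:dp}
There is $K=K(q,k)$ such that the following holds for large $n$. Let $X\subseteq G$ be $k$-graphs on $n$ vertices with $\delta_{k-1}(G)\ge(1-1/K)n$ and $\Delta_{k-1}(X)\le d$, where $n^{1-1/k}\log n\le d\le n/K$. Then there are $A_0\subseteq G\setminus X$ with $\Delta_{k-1}(A_0)\le Kd$ and a family $\cZ$ of cliques in $A_0\cup X$ with the following properties. Each edge lies in at most $K$ members of $\cZ$. For every $K_q^{(k)}$-divisible $Y\subseteq X$, the $k$-graph $A_0\cup Y$ is an edge-disjoint union of members of $\cZ$.
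\end{theorem}

\begin{lemma}[Montgomery \cite{Mon}]\label{lem:mon}
For all large $s$ there is a bipartite graph of maximum degree at most $100$ with classes $P$ and $Q\cup T$, where $|P|=3s$ and $|Q|=|T|=2s$, in which $P$ can be perfectly matched to $Q\cup T'$ for every $s$-set $T'\subseteq T$.
\end{lemma}

We build gadgets on $V$ together with an unlimited supply of \emph{new} vertices, and map them into $H$ afterwards. The vertices of $V$ are \emph{old}. The \emph{added} vertices of a construction are the new vertices introduced by it.

For a $(k-1)$-graph $\lambda$ and $u\notin V(\lambda)$, the \emph{star} with \emph{base} $\lambda$ and \emph{centre} $u$ is $u*\lambda=\{S\cup\{u\}:S\in\lambda\}$. A \emph{device of type $L$} is a list of bases, each a copy of $L$, together with a set of \emph{states}. A state $\sigma$ gives each base a centre so that the resulting stars are edge-disjoint. Their union is denoted by $E(\sigma)$. The \emph{size} of a device is its number of bases plus its number of vertices. A device is \emph{balanced} if the vertex degrees of $E(\sigma)$ do not depend on $\sigma$. The bases are fixed and have equally many edges, so this holds exactly when the multiset of centres does not depend on $\sigma$.

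A \emph{frame} is a collection of vertex-disjoint bases together with a fixed set of equally many further vertices. In each state these vertices are assigned bijectively to the bases as centres. A frame can be placed inside a copy of a factor, and a change of state then only permutes vertices of that copy. The first lemma turns balanced devices into frames.

\begin{lemma}[Framing]\label{lem:frame}
Let $L,L'$ be types, and consider a balanced device of type $L$. There is a collection of frames with the same states, of total size bounded in terms of the size of the device, with the following properties.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item In state $\sigma$ the stars are edge-disjoint and have union $E(\sigma)\cup E_0$. Here $E_0$ is fixed, and each of its edges contains an added vertex.
\item Every $k$-subset of the vertex set of a base contains an added vertex, lies in no other base, and is not an edge of any star.
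\item Each frame has at most one base of type $L$, apart from bases of type $L'$.
\item The non-added vertices of any star lie in one star of the original device.
\end{enumerate}
\end{lemma}

An \emph{$i$-pod} consists of $i$ disjoint ordered pairs $(u_1,v_1),\ldots,(u_i,v_i)$ of old vertices. A \emph{transversal} contains one vertex from each pair. We identify the pod with the function on $i$-sets that equals $(-1)^j$ on transversals containing $j$ of $v_1,\ldots,v_i$, and equals $0$ elsewhere. A function $x$ from the $i$-subsets of $V$ to an abelian group is \emph{null} if $\sum_{I\supseteq T}x(I)=0$ whenever $|T|<i$.

\begin{lemma}[Shifters]\label{lem:shift}
Let $2\le i\le k-1$.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item There is a family $\cP_i$ of $i$-pods such that every null function is a combination of them with coefficients in its group, and every $j$-set with $0\le j\le i$ lies in a transversal of $O(n^{i-j})$ of them.
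\item Let $P$ be an $i$-pod, and let $L$ be a type with an $(i-1)$-set of degree $a\ge1$. There is a balanced device of type $L$ and size $O(1)$ with two states, called a \emph{shifter}, with the following properties. The sets $E(0)$ and $E(1)$ are disjoint, each of their edges contains an added vertex, and the old vertices of each star lie in a transversal of $P$. Modulo $M$, the function $d_{E(1)}-d_{E(0)}$ vanishes on sets of size less than $i$ and equals $aP$ on $i$-sets. On $j$-sets with $i<j<k$, its values modulo $M$ are integer combinations of degrees of $(j-1)$-sets in $L$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Selectors]\label{lem:select}
For every type $L$ and all cliques $Z_1,\ldots,Z_m$ there is a device of type $L$ with states $1,\ldots,m$, of size bounded in terms of $m$, such that $E(i)=Z_i\cup E_0$. Here $E_0$ is fixed, and each of its edges contains an added vertex. The non-added vertices of any star lie in one $Z_i$.
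\end{lemma}

The \emph{value} of a family of cliques is the sum of the indicator vectors of their vertex sets. Write $d_{\cZ}(I)$ for the number of members of $\cZ$ containing $I$. The next lemma splits one global condition on values into conditions of bounded size.

\begin{lemma}[Routing]\label{lem:route}
Let $\cY_0\subseteq\cZ$ be families of cliques on $V$. There is a family $\cW$ of edge-disjoint cliques, each with at most one old vertex, and a collection of \emph{gates}. A gate is a set of $O(1)$ cliques from $\cZ\cup\cW$, at most one of them from $\cZ$, together with a \emph{target} value. Moreover, the following hold.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item Each clique lies in at most two gates, and $|\cW|=O(|\cZ|+n^2)$. Each old vertex $v$ lies in $O(d_{\cZ}(v)+n)$ members of $\cW$, and each new vertex lies in at most two.
\item If $\cY\subseteq\cZ$ has the same value as $\cY_0$, then $\cY\cup\cW$ can be distributed among the gates so that each gate receives a subset of its own cliques with its target value.
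\end{enumerate}
\end{lemma}

A family of sets, possibly with repetitions, is \emph{$\eta$-sparse} if each $I\subseteq V$ with $0\le|I|<k$ lies in at most $\eta n^{k-|I|}$ of them.

\begin{lemma}[Placement]\label{lem:place}
Let $1/n\ll\eta\ll\rho\ll1/K$, and let $\delta_{k-1}(G)\ge(1-\rho)n$. Consider an $\eta$-sparse family of \emph{cells}, each a set of at most $K$ old or new vertices, and a family of \emph{blocks}, each a set of at most $\rho n$ such vertices. Suppose that each new vertex lies in at most $K$ cells and at most $K$ blocks. Then the identity on $V$ extends to a map sending the new vertices to $V$ such that
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item it is injective on every cell and every block;
\item distinct $k$-sets that lie in cells and contain new vertices are mapped to distinct edges of $G$;
\item the images of the cells form an $O_K(\eta)$-sparse family.
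\end{enumerate}
\end{lemma}

We deduce Theorem~\ref{thm:abs} from these five lemmas, and prove them in Sections~\ref{sub:devices} and~\ref{sub:route}.

\subsection{Proof of Theorem~\ref{thm:abs}}

\noindent\textbf{Proof outline.}
Shifters make the leftover divisible by a clique. Only $O(n^i)$ of them are needed for $i$-sets, which is why $i$-frequent degrees suffice. Theorem~\ref{thm:dp} then splits the leftover into cliques, the routing lemma sends these to gates, and selectors cover them. All these devices are framed and placed in a few of the factors, which are completed last.

\begin{proof}
Choose $p\ll\beta\ll\rho\ll\alpha$. In each factor fix a \emph{popular} type, shared by $\Omega(n)$ of its vertices.

To \emph{host} a frame in a factor, choose for each base $\lambda$ a vertex $x$ of the same type, called a \emph{site}, and map the link of $x$ isomorphically onto $\lambda$. In any given state, map $x$ to the centre of $\lambda$. We require the frames hosted in one factor to be vertex-disjoint and to have at most $\rho n$ vertices in total, and their sites to be at pairwise distance at least $4$. Then every state gives an injective partial map, and its image does not depend on the state. An edge of the factor lying in its domain either contains a site and is mapped into a star, or is mapped to a $k$-subset of a base.

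A factor is \emph{unavailable} for a frame if the frames it already hosts meet that frame or have at least $\rho n/2$ vertices. An available factor always has room for $O(1)$ further sites of its popular type.

\smallskip
\noindent\textbf{Step 1: Shifters.}
Let $a$ be $i$-frequent. The factors contain $\Omega(Cn^i)$ vertices whose link has an $(i-1)$-set of degree $a$. By the pigeonhole principle, $\Omega(Cn^i)$ of them have the same type $L$ and lie in factors of the same popular type $L'$. Since $N\le n^{k-1}$, we can earmark at most $\beta n^{k-1}$ of these factors that together contain $\Omega(\beta Cn^i)$ vertices of type $L$. For each pod in $\cP_i$ take $M$ shifters of type $L$ for the degree $a$, and apply Lemma~\ref{lem:frame} to each of them with $L'$. Do this for all $i$ and all $i$-frequent $a$.

Host the resulting frames greedily in their earmarked factors, in increasing order of $i$. Up to level $i$ there are $O(n^i)$ frames, and each vertex lies in $O(n^{i-1})$ of them. So $O(n^{i-1}/\rho)$ factors are unavailable for the next frame. Thus only $O(n^i/\rho)$ vertices of type $L$ lie in an unavailable factor or within distance $3$ of a site. Since $C=1/p$, a suitable vertex remains, and its factor can host the frame by Lemma~\ref{lem:frame}(iii).

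Let $Y_1$ be the union of the sets $E(1)$ over all shifters. For each $e\in Y_0\cup Y_1$ take a complete $k$-partite $k$-graph $K_e$ with parts of size $M$ that contains $e$ and otherwise has private new vertices. In $K_e$, every set of fewer than $k$ vertices has degree divisible by $M$. Let $W$ be the union of the $K_e\setminus\{e\}$.

Apply Lemma~\ref{lem:place} to $H\setminus X$. The cells are the vertex sets of the $K_e$ and of all stars of the frames, one for each base and each of its centres. There is one block for each factor, formed by the frames it hosts. The cells are $O(p)$-sparse by Lemma~\ref{lem:shift} and Lemma~\ref{lem:frame}(iv). We identify all these objects with their images. Let $X^+$ consist of $X$, $W$ and the sets $E(0)\cup E(1)$ of all shifters. Then $\Delta_{k-1}(X^+)=O(pn)$.

Let $Y$ satisfy \eqref{eq:admissible}. Given states of the shifters, let $Y^+$ be the part of $Y\cup(X^+\setminus X)$ that they leave uncovered. Its vertex degrees depend neither on $Y$ nor on the states. We claim that for suitable states $Y^+$ is $K_q^{(k)}$-divisible.

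With all states equal to $0$ we have $Y^+=Y\cup Y_1\cup W$, so $d_{Y^+}\equiv d_Y-d_{Y_0}\pmod M$ on sets of size less than $k$. Thus sets of size $0$ or $1$ have degree divisible by $M$. For $2\le j<k$, all $j$-sets have degree divisible by $g_j$, as $g_j\mid M$.

Suppose that $M$ divides the degrees of all sets of size less than $i$. Since
\[
 \sum_{I\supseteq T,\ |I|=i}d_{Y^+}(I)=\binom{k-|T|}{i-|T|}d_{Y^+}(T),
\]
the degrees of the $i$-sets form a null function with values in $g_i\mathbb Z/M\mathbb Z$. The $i$-frequent integers generate this group. By Lemma~\ref{lem:shift}, switching suitable shifters of level $i$ makes this function zero. Modulo $M$, this does not affect smaller sets. It also preserves divisibility by $g_j$ for $j>i$, because the degree of a $(j-1)$-set in a link is the degree of a $j$-set in a factor. Doing this for $i=2,\ldots,k-1$ proves the claim.

\smallskip
\noindent\textbf{Step 2: Gates.}
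Delete from $H$ the edges supplied by Lemma~\ref{lem:place} that are not in $X^+$. Apply Theorem~\ref{thm:dp} to the remaining $k$-graph and $X^+$. We obtain $A_0$ of maximum codegree $O(pn)$ and an $O(p)$-sparse family $\cZ$. For each $Y$ satisfying \eqref{eq:admissible}, some $\cY\subseteq\cZ$ decomposes $A_0\cup Y^+$. The value of $\cY$ is the vertex degree vector of $A_0\cup Y^+$ divided by $\binom{q-1}{k-1}$, so it does not depend on $Y$. Apply Lemma~\ref{lem:route}, taking for $\cY_0$ the family that arises from $Y_0$.

Since $N=\Omega(n^{k-1})$, we can choose $\lfloor\beta n^{k-1}\rfloor$ factors that were not earmarked and have the same popular type $L$. Consider a gate. Its cliques are edge-disjoint, and all its subsets with the target value have the same size $t$. Take $t$ selectors of type $L$ for its cliques. Together they form a device with one state for each subset with the target value. In that state it covers the cliques of this subset and a fixed set of further edges. Hence it is balanced. Apply Lemma~\ref{lem:frame} to it with $L'=L$.

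The old vertices of each resulting star lie in a single clique of the gate. If there are two or more of them, this clique belongs to $\cZ$. By Lemma~\ref{lem:route}(i), and since $k\ge3$, the vertex sets of all these stars are $O(p)$-sparse. In particular, only $O(pn^{k-1}/\rho)$ factors are ever unavailable for a frame. So we can host the frames greedily in the chosen factors. Apply Lemma~\ref{lem:place} as before, avoiding $X^+\cup A_0$ and all edges supplied in Step~1.

For $Y$ satisfying \eqref{eq:admissible}, set the shifters as in Step~1, and set the gates according to the distribution of $\cY\cup\cW$. Then the stars of all frames are edge-disjoint, and their union is $Y$ together with a fixed subset of $H\setminus X$. By Lemma~\ref{lem:frame}(ii), the edges of the hosting factors that lie inside bases are mapped to further distinct edges of $H\setminus X$. These do not depend on the states.

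\smallskip
\noindent\textbf{Step 3: Completion.}
Let $\cC$ index the $O(\beta n^{k-1})$ factors that host frames. Fix any states. Then each of these factors gives a $\frac12$-task with $m\ge(1-\rho)n$. An open edge contains no site, and its embedded part lies in one base. The images of the cells are $O(p)$-sparse, so all loads are $O(\beta)$.

Delete from $H$ the edges of $X^+\cup A_0$ and all edges supplied by Lemma~\ref{lem:place}. The remaining $k$-graph has minimum codegree $(1-O(p))n$, so it is $(1,\rho)$-typical on each unused set. Complete the tasks in it by Lemma~\ref{lem:complete}. A change of states only permutes the images of the sites of each factor, so the same completions work for all states. Let $A$ be the set of edges outside $X$ covered by the completed factors in the states of Step~2. It does not depend on $Y$, and its maximum codegree is at most $\rho n+O(pn)\le\alpha n$.
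\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:frame}, \ref{lem:shift} and~\ref{lem:select}}\label{sub:devices}

We use polynomial decompositions of blow-ups, as in the clique exchange construction of Keevash~\cite{Kee3}. Let $\lambda$ be a base. Let $\FF$ be a product of sufficiently large finite fields whose order is divisible by $M$. Choose units $t_y\in\FF$, $y\in V(\lambda)$, whose differences are units. Let $\lambda^\FF$ be the blow-up of $\lambda$ on $V(\lambda)\times\FF$, where $(y,0)$ is identified with $y$ and all other vertices are added.

For a polynomial $h$ over $\FF$ of degree at most $k-1$, let $\lambda_h$ be the copy of $\lambda$ on the vertices $(y,h(t_y))$. Thus $\lambda_0=\lambda$. Let $\cD_z$ consist of the $\lambda_h$ for which the coefficient of $t^{k-1}$ in $h$ is $z$. Interpolation gives the following facts.
\begin{itemize}
\item Each $\cD_z$ is a decomposition of $\lambda^\FF$.
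\item The copies belonging to distinct polynomials share at most $k-1$ vertices.
\item If $z-z'$ is a unit, then $\lambda_{h+zt^{k-1}}$ and $\lambda_{h+z't^{k-1}}$ are vertex-disjoint.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:frame}]
Let $\lambda$ be a base and $U$ a set of $m$ vertices outside it. Choose $z_1=0,z_2,\ldots,z_m\in\FF$ whose differences are units. The \emph{permuter} on $\lambda$ and $U$ has the bases in $\cD_{z_1},\ldots,\cD_{z_m}$. For a bijection $\pi:[m]\to U$, all bases in $\cD_{z_j}$ receive the centre $\pi(j)$. For every $\pi$, the stars decompose $U*\lambda^\FF:=\bigcup_{u\in U}u*\lambda^\FF$. If the base $\lambda$ itself is omitted, they decompose $(U*\lambda^\FF)\setminus(\pi(1)*\lambda)$.

\smallskip
\noindent\textbf{Separating the bases.}
Let $\lambda$ be a base of the device, and let $U$ be the set of its centres over all states. Form a private blow-up $\lambda^\FF$. Replace $\lambda$ by the bases in $\cD_1$ together with, for each $\lambda'\in\cD_0\setminus\{\lambda\}$, a permuter on $\lambda'$ and $U$ that has its own added vertices and omits $\lambda'$.

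In a state where $\lambda$ had centre $u$, give all bases in $\cD_1$ the centre $u$, and take $\pi(1)=u$ in each permuter. The stars then decompose
\[
 (u*\lambda)\ \cup\ \bigcup_{\lambda'\in\cD_0\setminus\{\lambda\}}U*(\lambda')^\FF .
\]
The second part is fixed, and each of its edges contains an added vertex.

A base in $\cD_1$ has at most $k-1$ vertices in $\lambda$, and a base in the permuter on $\lambda'$ has at most $k-1$ vertices in $\lambda^\FF$. Two bases from the same blow-up share at most $k-1$ vertices. A star edge containing an added vertex of this construction has its centre in $U$, which is disjoint from all these bases. So after treating every base in this way we have a device with properties (i), (ii) and (iv). It is still balanced.

\smallskip
\noindent\textbf{Fixing the sets of centres.}
Start one frame for each base of this device. We extend these incomplete frames by the following operation.

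Suppose that we are given $m$ of them and sets $T_1,\ldots,T_m$ of a common size $s\ge2m$. By Hall's theorem, we can successively order each $T_j$ as $u_{j,1},\ldots,u_{j,s}$ so that $u_{1,b},\ldots,u_{m,b}$ are distinct for each $b$. For each $b$, take a permuter on an entirely new copy $\lambda$ of $L'$ and the set $\{u_{1,b},\ldots,u_{m,b}\}$. Add its base $\lambda_{z_jt^{k-1}}$ to the $j$-th given frame. For each nonzero $h$ of degree at most $k-2$, its bases $\lambda_{h+z_jt^{k-1}}$, $j\in[m]$, form a further frame on their own. Now the $m$ given frames can take $T_1,\ldots,T_m$ as the sets of centres of their additional bases in any order, and the set of additional edges is always the same. We call this operation an \emph{exchange}.

Let $u$ be a centre of the device. In every state it is the centre of the same number $m_u$ of bases. Add a vertex $u'$ and a large set $Q_u$. Make an exchange among the frames whose first base has centre $u$ in some state, with $m_u$ of the sets equal to $Q_u\cup\{u'\}$ and the others equal to $Q_u\cup\{u\}$. Next let $Q$ consist of all the vertices $u'$ and sufficiently many further added vertices. Make an exchange among all the frames we started with, using the set $Q\setminus\{u'\}$ exactly $m_u$ times for each $u$.

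Consider a frame whose first base has the set $U$ of possible centres, in a state where its centre is $u$. Give it the sets $Q_u\cup\{u'\}$ and $Q\setminus\{u'\}$, and the set $Q_v\cup\{v\}$ for each $v\in U\setminus\{u\}$. The multiplicities allow this for all frames at once. The frame then uses every vertex of $U\cup Q\cup\bigcup_{v\in U}Q_v$ exactly once as a centre, whatever the state. All bases in the exchanges consist of added vertices that are never centres, so (i)--(iv) hold.
\end{proof}

Part (i) of Lemma~\ref{lem:shift} is a form of the classical description of null designs~\cite{GJ,GLL}. Shifters were used to improve divisibility in~\cite{GKLO}.

\begin{proof}[Proof of Lemma~\ref{lem:shift}]
(i) Call $I=\{u_1<\cdots<u_i\}$ a \emph{ballot set} if $u_j\ge2j$ for all $j$. For such a set, let $v_j$ be the largest integer below $u_j$ that is not among $u_1,v_1,\ldots,u_{j-1},v_{j-1}$. Then $v_j\ge u_j-2j+1\ge1$. This defines a pod $P_I$, and we let $\cP_i$ consist of these pods. The bound on transversals follows from $u_j-v_j<2i$.

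Pods are null. Also $P_I(I)=1$, and every other transversal of $P_I$ has a smaller sum than $I$. Treat the ballot sets in decreasing order of their sums. By subtracting multiples of pods, we reduce any null function to one that vanishes on all ballot sets.

It remains to show that the support of a nonzero null function $x$ contains a ballot set. We use induction on $i$, the case $i=0$ being trivial. Let $u$ be the largest vertex appearing in the support, and let $x(I)\ne0$. By inclusion--exclusion,
\[
 x(I)=\sum_{T\subseteq[u]\setminus I}(-1)^{|T|}\sum_{I'\supseteq T}x(I').
\]
The right side vanishes if $u<2i$, so $u\ge2i$. The function $S\mapsto x(S\cup\{u\})$ on the $(i-1)$-subsets of $[u-1]$ is null and nonzero, so its support contains a ballot set $S$. Then $S\cup\{u\}$ is a ballot set in the support of $x$.

(ii) Let $\{y_2,\ldots,y_i\}$ have degree $a$ in $L$, and put the other vertices of $L$ on fixed added vertices. Placing each $y_j$ on $u_j$ or on $v_j$ gives $2^{i-1}$ copies $\lambda$ of $L$. Give a copy the sign $+$ if it uses an even number of the $v_j$, and the sign $-$ otherwise. Blow up each copy with its own added vertices. Let $\Lambda^\pm$ be the union of the graphs $\lambda^\FF\setminus\lambda$ over the copies of sign $\pm$. These graphs are edge-disjoint, and each is decomposed by its family $\cD_0\setminus\{\lambda\}$. The members of these families are our bases.

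In state $0$, the bases in $\Lambda^+$ have centre $u_1$ and those in $\Lambda^-$ have centre $v_1$. In state $1$ the two centres are interchanged. There are equally many bases of each sign, so the device is balanced. The assertions about its edges and stars are immediate.

The function $d_{E(1)}-d_{E(0)}$ vanishes on sets containing both or neither of $u_1$ and $v_1$. Let $T$ avoid both, with $|T|\le k-2$. The degree of $T$ in each $\lambda^\FF$ is divisible by $M$. So modulo $M$ the function equals $\sum_\lambda\operatorname{sign}(\lambda)d_\lambda(T)$ at $T\cup\{u_1\}$, and the negative of this at $T\cup\{v_1\}$. This sum is zero unless $T$ contains exactly one of $u_j,v_j$ for each $j\ge2$. If $T$ consists of just these $i-1$ vertices, the sum is $\pm a$, with the sign given by $P$.
\end{proof}

The next proof moves a clique one vertex at a time, like the transformers of \cite{BKLO,GKLO}.

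\begin{proof}[Proof of Lemma~\ref{lem:select}]
Let $Z$ and $Z'$ be cliques on disjoint sets $\{z_1,\ldots,z_q\}$ and $\{z'_1,\ldots,z'_q\}$. For each $a\in[q]$, decompose the complete $(k-1)$-graph on $\{z'_1,\ldots,z'_{a-1},z_{a+1},\ldots,z_q\}$ into copies of $L$. Give these bases the centre $z_a$ in one state and $z'_a$ in the other.

For $a_1<\cdots<a_k$, let $e_j=\{z'_{a_1},\ldots,z'_{a_j},z_{a_{j+1}},\ldots,z_{a_k}\}$. The stars with index $a_j$ cover $e_{j-1}$ in the first state and $e_j$ in the second. So the device covers either $Z$ or $Z'$, together with a fixed set of edges that meet both.

For arbitrary cliques $Z,Z'$, add two disjoint new cliques $Z'',Z'''$. Combine the devices for $(Z,Z'')$, $(Z'',Z''')$ and $(Z''',Z')$, all in the same state. The result is a \emph{mover}. It covers either $Z$ or $Z'$, together with a fixed set of edges, each of which contains one of its added vertices.

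By Theorem~\ref{thm:gklo}, there is a complete $k$-graph $K$ on added vertices that is $K_q^{(k)}$-divisible and has a $K_{q-1}^{(k)}$-decomposition. Let $R_1,\ldots,R_b$ be the vertex sets in this decomposition. Add vertices $x_{i,j}$ for $i\in[m]$ and $j\in[b]$, and put
\[
 P_i:=\bigcup_{j=1}^b x_{i,j}*\binom{R_j}{k-1}.
\]
The $P_i$ are edge-disjoint. Decomposing each $\binom{R_j}{k-1}$ into copies of $L$ gives a device that covers exactly $P_i$ in state $i$. Since $P_i\cup K$ is an edge-disjoint union of $b$ cliques, $P_i$ is $K_q^{(k)}$-divisible. Write $|P_i|=s\binom qk$, where $s\ge1$ does not depend on $i$.

For each $i$, take a large $K_q^{(k)}$-divisible complete $k$-graph on $V(P_i)$ and private added vertices. For every $k$-subset of $V(P_i)$, delete a clique that contains it, has no other vertex in $V(P_i)$, and meets the other deleted cliques only in $V(P_i)$. Call the result $A_i$. It has no edge inside $V(P_i)$. By Theorem~\ref{thm:gklo}, both $A_i$ and $A_i\cup P_i$ decompose into cliques.

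Finally, add a family $\cZ^*$ of $s-1$ disjoint new cliques. For each $i$, pair the cliques decomposing $A_i\cup P_i$ with the following equally many cliques: those decomposing $A_i$, those in $\cZ^*$, and $Z_i$. Take a mover for each pair.

In state $i$, the first device covers $P_i$, and the movers with index $i$ cover $A_i$, $\cZ^*$ and $Z_i$. For each $i'\ne i$, the movers with index $i'$ cover $A_{i'}\cup P_{i'}$. No edge is covered twice, and apart from $Z_i$ the covered set does not depend on $i$.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:route} and~\ref{lem:place}}\label{sub:route}

\begin{proof}[Proof of Lemma~\ref{lem:route}]
Let $\mathbf e_v$ be the unit vector of $v\in V$. We use formal \emph{labels} $\langle u,v\rangle$ for $u<v$, with vector $\mathbf e_v-\mathbf e_u$, and $\langle v\rangle$, with vector $q\mathbf e_v$. A \emph{wire} is a pair $(W^0,W^1)$ of families of cliques such that the value of $W^1$ minus that of $W^0$ is the vector of its label.

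We build each wire on its own $q\times q$ grid of new vertices. For $\langle u,v\rangle$, let $W^0$ consist of the columns and $W^1$ of the rows, except that one grid point is replaced by $u$ in its column and by $v$ in its row. For $\langle v\rangle$, let $W^0$ consist of the columns. Let $W^1$ consist of the diagonal and of the rows, where the diagonal point of each row is replaced by $v$. Two cliques of a wire share at most one vertex. The family $\cW$ will be the union of all wires. Each wire joins two gates, one of which receives $W^0$ and the other $W^1$.

At first we allow one gate of unbounded size for each label, called its \emph{bus}. For $Z\in\cZ$ with least vertex $u$, the formal sum $\langle u\rangle+\sum_{v\in V(Z)\setminus\{u\}}\langle u,v\rangle$ has the value of $Z$ as its vector. Make a gate containing $Z$, and join it by one wire to the bus of each of these $q$ labels. If $Z\in\cY$, this gate receives $Z$ and the sides $W^0$. Otherwise it receives the sides $W^1$. The value received is the same in both cases.

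We also use the following \emph{relations}, which are formal sums with vector zero:
\begin{align}
 &-\langle u,v\rangle+\langle u,w\rangle+\langle w,v\rangle
   &&\bigl(v-u\ge2,\ w=\lfloor(u+v)/2\rfloor\bigr),\label{eq:split}\\
 &-q\langle u,v\rangle+\langle v\rangle-\langle u\rangle
   &&(u<v).\label{eq:carry}
\end{align}
Make $q-1$ gates for each relation \eqref{eq:split} and $d_{\cZ}(\{u,v\})+4$ gates for each relation \eqref{eq:carry}. If a label has coefficient $j$ in the relation, join the gate to its bus by $|j|$ wires. When the gate is \emph{off}, the bus receives $W^0$ from these wires if $j>0$, and $W^1$ if $j<0$. When the gate is \emph{on}, all these choices are reversed. The gate receives the same value in both cases.

For each bus, count the sides $W^1$ that it receives, and subtract the count obtained when $\cY$ is empty and all relation gates are off. These numbers are the coefficients of a formal sum $y$. Its vector is the value of $\cY$, and turning a gate on adds its relation to $y$.

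Start with all relation gates off, and treat the pairs $u<v$ in decreasing order of $v-u$. If $v-u\ge2$, first use \eqref{eq:split} at most $q-1$ times to make the coefficient of $\langle u,v\rangle$ a nonnegative multiple of $q$. Then, for every pair, use \eqref{eq:carry} until this coefficient lies in $\{0,\ldots,q-1\}$. A pair occurs with positive sign in at most four relations \eqref{eq:split}. So its coefficient never exceeds $d_{\cZ}(\{u,v\})+4(q-1)$, and there are enough gates. We finish with
\[
 y=\sum_{v<n}a_v\langle v,v+1\rangle+\sum_v b_v\langle v\rangle,\qquad 0\le a_v<q.
\]
The vector of $y$, taken modulo $q$, determines $a_1,a_2,\ldots$ in turn. The vector then determines every $b_v$. Hence the number of sides $W^1$ received by each bus is the same for all $\cY$ with the value of $\cY_0$.

It remains to replace the buses by gates of bounded size. Suppose that a bus has $m\ge1$ wires and receives $W^1$ from exactly $j$ of them. Apply Lemma~\ref{lem:mon} with $m\le s=O(m)$. Designate $m$ vertices of $T$ as \emph{terminals}, keep $s-j$ further vertices of $T$, and delete the rest of $T$. Turn each vertex of this graph into a gate, and each edge into a wire with the label of the bus. Attach the $m$ original wires to the terminals.

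Given $\cY$, take a matching that covers everything except the $m-j$ terminals receiving $W^0$ from their original wire. On matching edges give $W^1$ to the end in $P$, and on all other edges give it $W^0$. Every gate in $P$ then receives exactly one side $W^1$, and every other gate of this graph receives exactly one side $W^0$. So each gate receives a fixed value. This proves (ii).

Before the last replacement, $O(d_{\cZ}(v)+n)$ wires have a label involving $v$. The replacement multiplies the number of wires with each label by $O(1)$. This proves (i).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:place}]
For each new vertex, add the union of the cells containing it as a further block. Map the new vertices one at a time, each uniformly among the choices that preserve (i) and (ii) for the vertices mapped so far. The further blocks ensure that $k$-sets completed at the same step have distinct images.

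Stop if the partial images of the cells cease to be $K'\eta$-sparse, where $K'=7K^2(3K)^k$. Until then, the edges already used have maximum codegree $O_K(\eta n)$. So only $O_K(\rho n)\le n/2$ choices are excluded at each step, and each value has conditional probability at most $2/n$.

Split the cells into $K^2$ classes so that cells in one class share no new vertex. Fix $I\subseteq V$ with $1\le|I|<k$. The probability that the image of a cell $Q$ ever contains $I$ is at most $(2K/n)^{|I\setminus Q|}$. For several cells in one class, the probability that this happens for all of them is at most the product of these bounds. By sparseness, the bounds add up to at most $\mu:=(3K)^k\eta n^{k-|I|}$. So the probability that $t=\lceil6\mu\rceil$ images from one class contain $I$ is at most $\mu^t/t!\le2^{-t}$. Since $\mu\ge\eta n$, a union bound shows that with high probability we never stop.
\end{proof}

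\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $1/n\ll\gamma\ll\beta\ll p\ll\alpha\le\alpha_0/2$, and put $C=1/p$. Let $X$ contain each edge of $H$ independently with probability $p$. With high probability $\Delta_{k-1}(X)\le2pn$ and $X$ is $(p,\beta)$-typical on $V$. Fix such an $X$.

Apply Lemma~\ref{lem:complete} to $\lceil\beta n^{k-1}\rceil$ auxiliary copies of $F_1$, each starting from the empty map. All loads are $O(\beta)$. We obtain an $r$-regular subgraph of $X$ with $\beta n^{k-1}\le r\le2\Delta\beta n^{k-1}$. Let $Y_0$ be its complement in $X$, and let $A$ and $\cC$ be given by Theorem~\ref{thm:abs}.

The $k$-graph $A\cup Y_0$ decomposes into $(F_c)_{c\in\cC}$, and $X\setminus Y_0$ is $r$-regular. So $H':=H\setminus(A\cup X)$ is regular, and the degrees of the factors with $c\notin\cC$ add up to the degree of $H'$ plus $r$. Also $\delta_{k-1}(H')\ge(1-\alpha_0)n$. By Theorem~\ref{thm:cover}, these factors have edge-disjoint copies in $H'\cup X$ that cover $H'$. Let $Y\subseteq X$ be the set of edges they leave uncovered.

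The copies use exactly $r$ edges of $X$ at each vertex, so $Y$ and $Y_0$ have the same vertex degrees. Now let $|I|=i$ with $2\le i\le k-1$. The $k$-graph $A\cup Y$ is obtained from $H$ by deleting copies of some of the $F_c$, and $A\cup Y_0$ is a union of such copies. So $g_i$ divides the degree of $I$ in both, and $d_Y(I)\equiv d_{Y_0}(I)\pmod{g_i}$. Thus \eqref{eq:admissible} holds, and $A\cup Y$ decomposes into $(F_c)_{c\in\cC}$. Together with the copies already found, this decomposes $H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In both parts the conditions are clearly necessary. For (i), the degree of $F$ is $\gcd_1(F)$, so we take $N=\binom{n-1}{k-1}/\gcd_1(F)=\Omega(n^{k-1})$ copies of $F$. For $i\le k-2$, every positive degree of an $i$-set of $F$ is $i$-frequent. The same holds for $i=k-1$ if $C'$ is large in terms of $C$, $k$ and $\Delta$. Hence $g_i=\gcd_i(F)$, and Theorem~\ref{thm:main} applies. For (ii), every edge contains an $i$-set of degree one for each $2\le i\le k-1$. So $1$ is $i$-frequent, and every $g_i$ equals $1$.
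\end{proof}

\begin{thebibliography}{99}
\raggedright

\bibitem{BS} R.~F. Bailey and B. Stevens, Hamiltonian decompositions of complete $k$-uniform hypergraphs, \emph{Discrete Math.} 310 (2010).

\bibitem{Bar} Zs. Baranyai, On the factorization of the complete uniform hypergraph, in \emph{Infinite and Finite Sets}, North-Holland, 1975.

\bibitem{Bar2} Zs. Baranyai, The edge-coloring of complete hypergraphs I, \emph{J. Combin. Theory Ser. B} 26 (1979).

\bibitem{BKLO} B. Barber, D. K\"uhn, A. Lo and D. Osthus, Edge-decompositions of graphs with high minimum degree, \emph{Adv. Math.} 288 (2016).

\bibitem{CGL} Y. Cheng, S. Glock and A. Lane, On the factorization of Dirac hypergraphs, arXiv:2611.27781.

\bibitem{DP} M. Delcourt and L. Postle, Refined absorption: a new proof of the existence conjecture, arXiv:2402.17855.

\bibitem{EGJ} S. Ehard, S. Glock and F. Joos, Pseudorandom hypergraph matchings, \emph{Combin. Probab. Comput.} 29 (2020).

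\bibitem{EJ} S. Ehard and F. Joos, Decompositions of quasirandom hypergraphs into hypergraphs of bounded degree, preprint, 2020.

\bibitem{GJKKO} S. Glock, F. Joos, J. Kim, D. K\"uhn and D. Osthus, Resolution of the Oberwolfach problem, \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem{GKLO} S. Glock, D. K\"uhn, A. Lo and D. Osthus, The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$, \emph{Mem. Amer. Math. Soc.} 284 (2023).

\bibitem{GKO} S. Glock, D. K\"uhn and D. Osthus, Extremal aspects of graph and hypergraph decomposition problems, in \emph{Surveys in Combinatorics 2021}, Cambridge University Press, 2021.

\bibitem{GLL} R.~L. Graham, S.-Y.~R. Li and W.-C.~W. Li, On the structure of $t$-designs, \emph{SIAM J. Algebraic Discrete Methods} 1 (1980).

\bibitem{GJ} J.~E. Graver and W.~B. Jurkat, The module structure of integral designs, \emph{J. Combin. Theory Ser. A} 15 (1973).

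\bibitem{HLWY} J. Han, H. Lu, B. Wang and F. Yuan, Perfect matching in $k$-partite $k$-uniform hypergraphs, arXiv:2609.37290.

\bibitem{JKS} F. Joos, M. K\"uhn and B. Sch\"ulke, Decomposing hypergraphs into cycle factors, arXiv:2104.06333.

\bibitem{Kat} G.~O.~H. Katona, R\'enyi and the combinatorial search problems, \emph{Studia Sci. Math. Hungar.} 26 (1991).

\bibitem{Kee1} P. Keevash, The existence of designs, arXiv:1401.3665.

\bibitem{Kee2} P. Keevash, The existence of designs II, arXiv:1802.05900.

\bibitem{Kee3} P. Keevash, A short proof of the existence of designs, arXiv:2411.18291.

\bibitem{KSS} J. Koml\'os, G.~N. S\'ark\"ozy and E. Szemer\'edi, Blow-up lemma, \emph{Combinatorica} 17 (1997).

\bibitem{LM} A. Lo and K. Markstr\"om, Perfect matchings in $3$-partite $3$-uniform hypergraphs, \emph{J. Combin. Theory Ser. A} 127 (2014).

\bibitem{LWY} H. Lu, Y. Wang and F. Yuan, Perfect matching in $4$-partite $4$-uniform hypergraphs, arXiv:2607.15671.

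\bibitem{Mon} R. Montgomery, Spanning trees in random graphs, \emph{Adv. Math.} 356 (2019).

\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, Perfect matchings in large uniform hypergraphs with large minimum collective degree, \emph{J. Combin. Theory Ser. A} 116 (2009).

\end{thebibliography}

\end{document}
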